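\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{fact}{Fact}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}
\title{Monotonicity and Latent Index Models with Multiple Treatments}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent Instrumental variable analyses of a binary treatment can start from monotonicity or from a latent index model, and Vytlacil (2002) showed that the two are equivalent. With several unordered treatments, however, the standard index model is the additive random utility model, for which no such equivalence has been available. We settle the matter by examining who changes treatment under a marginal intervention. Monotonicity here means that no change in the instrument moves people between two treatments in both directions. Suppose that propensity scores vary continuously and that all margins between treatments are populated, in a sense we make precise. With four or more treatments, we show that monotonicity is equivalent to the additive model. The equivalence holds near every interior value of the propensity score, and globally under full support. It assumes neither utility maximization nor differentiability. With exactly three treatments the equivalence is false, and we give the additional condition that is necessary and sufficient. With discrete instruments, no condition involving a bounded number of instrument values can characterize the additive model.
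\end{abstract}

\section{Introduction}

Latent index models describe treatment selection as a comparison between an index, which the instrument moves, and an unobserved taste, which it does not. They underlie the marginal treatment effect and the policy parameters built from it (Heckman and Vytlacil 2005; Carneiro et al.\ 2010). For a binary treatment, their use rests on a theorem of Vytlacil (2002): the index model says no more than the monotonicity assumption of Imbens and Angrist (1994). Many decisions, however, involve several unordered options. For instance, a high school graduate may start work or enroll in a two-year, a public four-year, or a private four-year college.

To analyze such decisions, one line of research adopts the \emph{additive random utility model} (ARUM), in which each treatment has an index and an additive taste (e.g., Heckman et al.\ 2008; Kline and Walters 2016; Lee and Salani\'e 2018; Humphries et al.\ 2025). A second line restricts potential treatments directly. Vytlacil (2006) gives equivalence results for ordered treatments. Heckman and Pinto (2018) give one for \emph{unordered monotonicity}, a condition that the ARUM generally violates. Navjeevan and Pinto (2022) propose \emph{minimal monotonicity}, which forbids only two-way flows between a pair of treatments. The ARUM implies this condition. To our knowledge, it has remained open whether the converse holds, and whether any monotonicity condition is equivalent to the ARUM.

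In this article, we answer both questions. We take the language of marginal interventions from Zhou and Opacic (2022), who describe an intervention by the change it makes in the propensity score and then let that change shrink. A marginal intervention involves only people near the point of indifference, so it can be studied without large support. They use this idea to identify treatment effects within a given selection model. Our aim is to derive the selection model. Two small interventions, each favoring one treatment, are assigned the same size if together they move nobody between those two treatments. We show that this rule defines a common scale, and we then add up marginal interventions to obtain the index.

The answer depends on the number of treatments. With four or more, and with continuous variation in the propensity scores, the absence of two-way flows is equivalent to the ARUM (Theorem \ref{thm:main}). The two auxiliary conditions that we need are automatic for a binary treatment and hold in a wide class of nonseparable models. With three treatments, monotonicity is strictly weaker than the ARUM, and the gap is exactly a closure condition (Theorem \ref{thm:three}). With discrete instruments, there is no characterization of bounded size (Theorem \ref{thm:discrete}).

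Section 2 states the assumptions and the basic properties of marginal interventions. Section 3 proves the equivalence and draws out its implications for marginal interventional effects. Section 4 treats the cases in which it fails and compares our results with earlier ones. Section 5 offers concluding remarks.

\section{Selection Models}

\subsection{Potential Treatments}

There are $K=d+1$ treatments, labeled $0,1,\ldots,d$. The instrument takes values in an arbitrary set $\cZ$, and the random variable $A(z)$ is the treatment that a person would take at the value $z$. Covariates are held fixed. The propensity score is the vector $\pi(z)$ with entries $\pi_j(z)=\Pr[A(z)=j]$. For $j\neq k$, the \emph{flow} from $j$ to $k$ when the instrument moves from $z$ to $z'$ is
\[
F_{jk}(z,z')=\Pr[A(z)=j,\ A(z')=k].
\]
Note that $F_{jk}(z,z')=F_{kj}(z',z)$.

\begin{assumption}\label{a:mono}
Monotonicity: For all $z,z'$ and $j\neq k$, at most one of $F_{jk}(z,z')$ and $F_{kj}(z,z')$ is positive.
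\end{assumption}

This is minimal monotonicity, and for $K=2$ it is the condition of Imbens and Angrist (1994). It allows a reform to draw some students from work into two-year colleges while drawing others from two-year into four-year colleges. It only rules out that the same reform also moves people in the reverse direction between the same two options.

The next two assumptions require that certain kinds of people be present.

\begin{assumption}\label{a:sub}
Substitution: If $F_{jk}(z,z')>0$ and $l\notin\{j,k\}$, then $F_{jl}(z,z')+F_{lk}(z,z')>0$.
\end{assumption}

\begin{assumption}\label{a:margin}
Distinct Margins: If $F_{jk}(z,z')>0$, then for every $z''$,
\[
\Pr[A(z)=j,\ A(z')=k,\ A(z'')\in\{j,k\}]>0 .
\]
\end{assumption}

Assumption \ref{a:sub} says that all treatments compete with one another. If $k$ gains at the expense of $j$, then any third treatment gains from $j$ or loses to $k$. Assumption \ref{a:margin} says that some of the people who switch between $j$ and $k$ would not be drawn to a third treatment at a given third value of the instrument. Both hold automatically when $K=2$.

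Let $\cS=\{p\in(0,1)^K:\sum_jp_j=1\}$. Open sets and interior points of propensity scores are understood relative to $\cS$. The following assumption is used only for global statements.

\begin{assumption}\label{a:support}
Support: $\pi(\cZ)=\cS$.
\end{assumption}

\subsection{The Additive Random Utility Model}

We say that the ARUM holds on $\cZ'\subset\cZ$ if there are a function $\nu:\cZ'\to\R^K$ and a random vector $\varepsilon\in\R^K$ such that, for each $z\in\cZ'$, almost surely,
\begin{equation}\label{eq:arum}
A(z)\ \text{is the unique maximizer of}\ \nu_j(z)+\varepsilon_j .
\end{equation}
We normalize $\nu_0=\varepsilon_0=0$, and so regard $\nu$ as taking values in $\R^d$. Adding the inequalities satisfied by a person who switches from $j$ to $k$ gives
\begin{equation}\label{eq:onedir}
F_{jk}(z,z')>0\quad\Longrightarrow\quad \nu_k(z')-\nu_j(z')>\nu_k(z)-\nu_j(z).
\end{equation}
Thus the ARUM implies Assumption \ref{a:mono}.

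Assumptions \ref{a:sub} and \ref{a:margin} hold in the ARUM when tastes have full support. They also hold in much larger classes of models, whether or not monotonicity does.

\begin{proposition}\label{prop:rich}
Suppose that $A(z)$ is almost surely the unique maximizer of $U_j(z,\xi,\eta_j)$. Here $\xi$ is an arbitrary random element, the conditional law of $(\eta_0,\ldots,\eta_d)$ given $\xi$ has support $\R^K$, and each $U_j(z,\xi,\cdot)$ is an increasing bijection of $\R$. Then Assumptions \ref{a:sub} and \ref{a:margin} hold.
\end{proposition}

\begin{proof}
Condition on $\xi$. A finite list of strict utility comparisons defines an open set of values of $\eta$, so it has positive probability whenever some $\eta$ satisfies it. Suppose that some $\eta$ gives the strict choices $j$ at $z$ and $k$ at $z'$. Lowering all the other shocks yields the event in Assumption \ref{a:margin}.

For Assumption \ref{a:sub}, choose $\eta_l$ so that $U_k<U_l<U_j$ at $z$. At $z'$ we have $U_j<U_k$, and hence $U_l>U_j$ or $U_l<U_k$. In the first case, lowering all shocks except $\eta_j$ and $\eta_l$ produces a switch from $j$ to $l$. In the second, lowering all except $\eta_l$ and $\eta_k$ produces a switch from $l$ to $k$. Averaging over $\xi$ completes the proof.
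\end{proof}

\subsection{Marginal Interventions}

We first show that a move of the instrument matters only through the propensity score, and that a small change in the score affects few people. Recall that a \emph{strict weak order} is an asymmetric relation $\prec$ such that $a\prec c$ implies, for every $b$, that $a\prec b$ or $b\prec c$. Such a relation is transitive, and being tied (neither $a\prec b$ nor $b\prec a$) is an equivalence relation.

\begin{lemma}\label{lem:lip}
Under Assumptions \ref{a:mono} and \ref{a:sub}, for each pair $(z,z')$ the relation $F_{jk}(z,z')>0$ is a strict weak order on the treatments. Moreover,
\[
\Pr[A(z)\neq A(z')]\le d\,\|\pi(z)-\pi(z')\|_1 .
\]
\end{lemma}

\begin{proof}
The first claim restates the two assumptions. List the treatments so that all flows go upward. Every switcher crosses at least one of the $d$ gaps in the list. Nobody crosses downward, so the mass crossing a gap equals the change in the total propensity of the treatments above it. That change is at most $\|\pi(z)-\pi(z')\|_1$.
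\end{proof}

Instrument values with the same propensity score therefore induce the same choices almost surely. We may write $A(p)$ and $F_{jk}(p,p')$ for $p,p'\in\pi(\cZ)$, and the flows are continuous in $(p,p')$. Each margin now has an index of its own.

\begin{lemma}\label{lem:pair}
Under Assumptions \ref{a:mono}--\ref{a:margin}, let $O\subset\pi(\cZ)$ be open and connected. There are continuous functions $h_{jk}=-h_{kj}$ on $O$ such that
\[
F_{jk}(p,p')>0\quad\Longleftrightarrow\quad h_{jk}(p')>h_{jk}(p).
\]
For each $j$, the map $(h_{jk})_{k\neq j}$ is a homeomorphism from $O$ onto an open subset of $\R^d$.
\end{lemma}

\begin{proof}
Fix $j<k$ and write $p\prec p'$ if $F_{jk}(p,p')>0$. This relation is asymmetric by Assumption \ref{a:mono}. If $p\prec p'$, then by Assumption \ref{a:margin} a positive mass of the switchers take $k$ at $p''$, giving $p\prec p''$, or take $j$ there, giving $p''\prec p'$. So $\prec$ is a strict weak order on $O$. Its upper and lower contour sets are open by Lemma \ref{lem:lip}. Any such order on a connected separable space is represented by a continuous real function (Eilenberg 1941; Debreu 1954), which we call $h_{jk}$.

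If $h_{jk}(p)=h_{jk}(p')$ for all $k\ne j$, every treatment is tied with $j$. Then all flows vanish and $p=p'$. The map $(h_{jk})_{k\neq j}$ is thus continuous and injective, and invariance of domain gives the last claim.
\end{proof}

We use $t_j=h_{0j}$, $j=1,\ldots,d$, as coordinates on $O$. Raising $t_k$ alone is an intervention that favors treatment $k$ and causes no switching among the others. Lemma \ref{lem:lip} shows that, for distinct $j,k\ge1$, the function $h_{jk}$ depends only on $(t_j,t_k)$, is strictly decreasing in $t_j$, and is strictly increasing in $t_k$. For example, if $t_j$ is unchanged and $t_k$ rises, then $j$ is tied with $0$ and $0$ is below $k$, so $j$ is below $k$.

The question is whether the $\binom K2$ separate indices are differences of $K$ common ones. We call $\nu$ an \emph{additive index} on an open set $N\subset O$ if it is a homeomorphism from $N$ onto an open subset of $\R^d$ and, with $\nu_0=0$,
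\begin{equation}\label{eq:index}
F_{jk}(p,p')>0\quad\Longleftrightarrow\quad \nu_k(p')-\nu_j(p')>\nu_k(p)-\nu_j(p)
\end{equation}
for all $p,p'\in N$ and $j\neq k$.

\section{Equivalence with Four or More Treatments}

\subsection{General Result}

\begin{theorem}\label{thm:main}
Let $K\ge4$, and let Assumptions \ref{a:sub} and \ref{a:margin} hold.
\begin{enumerate}
\item[(a)] Under Assumption \ref{a:mono}, every interior point of $\pi(\cZ)$ has a neighborhood $N$ such that the ARUM holds on $\{z:\pi(z)\in N\}$.
\item[(b)] Under Assumption \ref{a:support}, the ARUM holds on $\cZ$ if and only if Assumption \ref{a:mono} holds.
\end{enumerate}
In both cases $\nu$ is a continuous one-to-one function of the propensity score, satisfies \eqref{eq:index}, and is unique up to location and a common positive scale.
\end{theorem}

The theorem concerns each person's potential treatments, and not only the choice probabilities. Selection may depend on unobservables of any dimension, and people need not be assumed to have preferences. Monotonicity forces them to behave as if they maximized utility with a taste vector of dimension $K-1$.

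The proof uses two published results. For the first, let $H$ be a function on a product of two open intervals. A \emph{step} is an ordered pair of points in one of the intervals. A step $\alpha=(a,a')$ in the first interval \emph{offsets} a step $\beta=(b,b')$ in the second, written $\alpha\asymp\beta$, if $H(a,b)=H(a',b')$. The \emph{closure condition}, due to Reidemeister, is
\begin{equation}\label{eq:closure}
\alpha\asymp\beta,\quad \alpha\asymp\beta',\quad \alpha'\asymp\beta\quad\Longrightarrow\quad\alpha'\asymp\beta'.
\end{equation}

\begin{fact}[Debreu 1960; Wakker 1989, Theorem III.4.1]\label{f:debreu}
Let $H$ be continuous, strictly decreasing in its first argument, and strictly increasing in its second. If $H$ satisfies \eqref{eq:closure}, there are continuous strictly increasing functions $\nu_1,\nu_2$ such that $H(a,b)$ and $\nu_2(b)-\nu_1(a)$ order the pairs $(a,b)$ in the same way.
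\end{fact}

\noindent Wakker's statement needs only the hexagon condition, which is a special case of \eqref{eq:closure}.

\begin{fact}[Saks and Yu 2005]\label{f:sy}
Let $C\subset\R^K$ be convex and let $f:C\to\{0,\ldots,d\}$. Suppose that $f(x)=j$ and $f(x')=k$ always imply $x'_k-x'_j\ge x_k-x_j$. Then there are real numbers $e_j$, $j\in f(C)$, such that $f(x)$ maximizes $x_j+e_j$ over $j\in f(C)$ for every $x\in C$.
\end{fact}

Throughout Sections 3.2--3.4, Assumptions \ref{a:mono}--\ref{a:margin} are in force, $d\ge2$, and $O$ is as in Lemma \ref{lem:pair}.

\subsection{A Common Scale for Marginal Interventions}

The following lemma is the only place where a fourth treatment is needed.

\begin{lemma}\label{lem:local}
If $d\ge3$, every point of $O$ has a neighborhood carrying an additive index whose range is a cube.
\end{lemma}

\begin{proof}
Let the point have coordinates $t^0$, and take an open box $I_1\times\cdots\times I_d\subset t(O)$ around it. For steps $\alpha$ in $I_j$ and $\beta$ in $I_k$, with $j\ne k$, write $\alpha\asymp\beta$ or $\beta\asymp\alpha$ if they offset each other under $h_{jk}$. This means that making the two steps together moves nobody between $j$ and $k$. Steps in three distinct coordinates can be made simultaneously, and ties are transitive by Lemma \ref{lem:lip}. Hence
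\begin{equation}\label{eq:trans}
\alpha\asymp\beta,\quad\beta\asymp\gamma\quad\Longrightarrow\quad\alpha\asymp\gamma
\qquad\text{for steps in three distinct coordinates.}
\end{equation}

Every sufficiently small step can be offset in any other coordinate. To see this, fix $l\ge2$ and $c^-<t^0_l<c^+$ in $I_l$. By continuity and strict monotonicity,
\[
h_{1l}(a',c^-)<h_{1l}(a,t_l^0)<h_{1l}(a',c^+)
\]
for all $a,a'$ in some open interval $I_1'$ around $t^0_1$, which we take to be the same for all $l$. By the intermediate value theorem, every step in $I_1'$ offsets a step of the form $(t_l^0,c)$ in $I_l$.

We now verify \eqref{eq:closure} for $h_{12}$ on $I_1'\times I_2$. Suppose that $\alpha\asymp\beta$, $\alpha\asymp\beta'$, and $\alpha'\asymp\beta$. Choose a step $\gamma$ in $I_3$ with $\alpha\asymp\gamma$. By \eqref{eq:trans}, both $\beta$ and $\beta'$ offset $\gamma$. From $\alpha'\asymp\beta\asymp\gamma$ we obtain $\alpha'\asymp\gamma$, and from $\alpha'\asymp\gamma\asymp\beta'$ we obtain $\alpha'\asymp\beta'$. Fact \ref{f:debreu} therefore supplies $\nu_1(t_1)$ and $\nu_2(t_2)$, which we normalize to vanish at $t^0$.

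For $l\ge3$ and $a\in I_1'$, let $c_l(a)$ be the unique solution of $h_{1l}(a,c)=h_{1l}(t_1^0,t_l^0)$ in $(c^-,c^+)$. The function $c_l$ is continuous and strictly increasing. Define $\nu_l$ by $\nu_l(c_l(a))=\nu_1(a)$. Choose $\delta>0$ so that the ranges of $\nu_1$ and $\nu_2$ contain $(-4\delta,4\delta)$, and consider only points with all $|\nu_j|<4\delta$. The \emph{size} of a step in coordinate $j$ is the signed change in $\nu_j$.

We claim that two steps in distinct coordinates offset each other if they have the same size $s$, with $|s|<2\delta$. This is true for coordinates 1 and 2 by construction. For $l\ge3$, the step $(c_l(a),c_l(a'))$ offsets $(a,a')$, which has the same size. By \eqref{eq:trans}, it offsets every step of size $s$ in coordinate 2. Such a step exists, so by \eqref{eq:trans} again it offsets every step of size $s$ in coordinate 1. Finally, two steps of size $s$ in distinct coordinates $l,l'\ge3$ offset a common step in coordinate 1, and hence each other.

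Let $N$ be the set on which all $|\nu_j|<\delta$, and take $p,p'\in N$ and distinct $j,k\ge1$. If the steps from $p$ to $p'$ in coordinates $j$ and $k$ have equal size, $h_{jk}$ is unchanged. If the step in coordinate $k$ is larger, we can lower its endpoint until the sizes agree, while keeping $|\nu_k|<3\delta$. This strictly lowers $h_{jk}(p')$ to $h_{jk}(p)$, so $h_{jk}(p')>h_{jk}(p)$. The remaining case follows by exchanging $j$ and $k$. For pairs involving treatment 0, \eqref{eq:index} holds because $\nu_k$ is a strictly increasing function of $t_k$.
\end{proof}

The scale obtained in this way is the only possible one.

\begin{lemma}\label{lem:unique}
(a) Near any common point of their domains, two additive indices satisfy $\tilde\nu=c\nu+b$ for some $c>0$ and $b\in\R^d$. (b) If the ARUM holds on $\{z:\pi(z)\in O\}$, its index depends on $z$ only through $\pi(z)$ and is an additive index on $O$.
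\end{lemma}

\begin{proof}
(a) On a small box, both $\nu_j$ and $\tilde\nu_j$ are continuous strictly increasing functions of $t_j$, so $\tilde\nu_j=G_j(\nu_j)$. For distinct $j,k\ge1$, \eqref{eq:index} gives
\[
G_j(x+s)-G_j(x)=G_k(y+s)-G_k(y)
\]
whenever these expressions are defined. The small increments of $G_j$ therefore do not depend on $x$. By continuity, the $G_j$ are affine with a common positive slope.

(b) Let $g_{jk}=\nu_k-\nu_j$. By \eqref{eq:onedir}, a larger value of $h_{jk}$ implies a larger value of $g_{jk}$. Call a level $c$ of $h_{jk}$ \emph{exceptional} if
\[
\sup\{g_{jk}:h_{jk}<c\}<\inf\{g_{jk}:h_{jk}>c\}.
\]
These gaps are disjoint for different $c$, so there are only countably many exceptional levels. On any other level $c$, the function $g_{jk}$ takes a single value, and it converges to that value whenever $h_{jk}\to c$.

Now fix a point of $O$ and a third treatment $l$. In the coordinates $(h_{jm})_{m\neq j}$, vary $h_{jl}$ alone. This keeps $h_{jk}$ fixed, while $h_{jl}$ and $h_{lk}$ both vary strictly monotonically by Lemma \ref{lem:lip}. We can thus find a point on the same level of $h_{jk}$ at which the levels of $h_{jl}$ and $h_{lk}$ are not exceptional. There $g_{jk}=g_{jl}+g_{lk}$ is continuous as a function of the propensity score, so the level of $h_{jk}$ is not exceptional either. It follows that each $g_{jk}$ is a continuous strictly increasing function of $h_{jk}$, which proves the claim.
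\end{proof}

\subsection{From Marginal to Finite Interventions}

Under full support, the local scales can be joined, and a finite intervention can be reached by a succession of marginal ones.

\begin{lemma}\label{lem:global}
Suppose that Assumption \ref{a:support} holds and that every point of $\cS$ has a neighborhood carrying an additive index. Then there is an additive index on $\cS$, and its range is convex.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:unique}(a), a local additive index has a unique continuation along any path, obtained by adjusting location and scale on each overlap. Since $\cS$ is simply connected, the monodromy principle gives a continuous map $\nu:\cS\to\R^d$ that is an additive index near each point. We must show that \eqref{eq:index} also holds for distant points. Fix $p,p'\in\cS$ and let
\[
B=\{w\in\cS:\ h_{jk}(w)\text{ lies weakly between }h_{jk}(p)\text{ and }h_{jk}(p')\text{ for all }j\neq k\}.
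\]

We first show that $B$ is compact. Fix $j$ and some $k\neq j$. Exchanging $p$ and $p'$ if necessary, suppose that $h_{jk}(p')\le h_{jk}(p)$, and pick $q$ with $h_{jk}(q)>h_{jk}(p)$. By Assumption \ref{a:margin}, a positive mass of people have $A(p)=j$, $A(q)=k$, and $A(p')\in\{j,k\}$. Since $F_{jk}(p,p')=0$, they take $j$ at $p'$. Thus $c_j=\Pr[A(p)=A(p')=j]$ is positive. For $w\in B$ and any $l\neq j$, at least one of $F_{jl}(p,w)$ and $F_{jl}(p',w)$ is zero. People who take $j$ at both $p$ and $p'$ therefore take $j$ at $w$, and $w_j\ge c_j$. Hence $B$ is bounded away from the boundary of $\cS$. It is also closed, so it is compact.

Next, let $P$ be the set of ordered pairs $(j,k)$ with $h_{jk}(p')\ge h_{jk}(p)$, and put
\[
R=\{w\in B:\ \nu_k(w)-\nu_j(w)\ge\nu_k(p)-\nu_j(p)\text{ for all }(j,k)\in P\}.
\]
This set is compact and contains $p$. Let $w$ maximize $\sum_{(j,k)\in P}h_{jk}$ over $R$, and suppose that $w\neq p'$. Let $T$ be the top class of the order on treatments induced by the move from $w$ to $p'$. It is a nonempty proper subset. Obtain $w'$ from $w$ by raising the indices of all treatments in $T$ by the same small amount relative to the others. This leaves $h_{jk}$ unchanged when $j$ and $k$ are both in $T$ or both outside it. For $j\notin T$ and $k\in T$,
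\[
h_{jk}(p)\le h_{jk}(w)<h_{jk}(w')<h_{jk}(p'),
\]
so $(j,k)\in P$ and $(k,j)\notin P$. Then $w'$ belongs to $R$ and has a larger objective value, a contradiction. We conclude that $p'\in R$. In other words,
\[
h_{jk}(p')\ge h_{jk}(p)\quad\Longrightarrow\quad \nu_k(p')-\nu_j(p')\ge\nu_k(p)-\nu_j(p).
\]
If the inequality on the left is strict, apply this implication to a point near $p'$ with a smaller value of $\nu_k-\nu_j$. The inequality on the right is then strict as well. This proves \eqref{eq:index} on $\cS$. In particular $\nu$ is injective, and so it is an additive index.

Finally, let $Q$ be the set of $x\in\R^d$ such that each $x_k-x_j$ lies weakly between its values at $\nu(p)$ and $\nu(p')$, where $x_0=0$. This set is convex. By \eqref{eq:index}, $Q\cap\nu(\cS)=\nu(B)$, which is nonempty, compact, and relatively open in $Q$. Hence $Q\subset\nu(\cS)$, and $\nu(\cS)$ contains the segment from $\nu(p)$ to $\nu(p')$.
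\end{proof}

\subsection{Individual Tastes}

So far the index describes flows in the population. We now attach a taste vector to each person.

\begin{lemma}\label{lem:taste}
Let $\nu$ be an additive index on $N$ with convex range $C$. If $C$ is bounded or $N=\cS$, the ARUM holds on $\{z:\pi(z)\in N\}$ with index $\nu$.
\end{lemma}

\begin{proof}
Write $A(x)$ for the potential treatment at index value $x\in C$, and set $x_0=0$. Let $D$ be a countable dense subset of $C$. By \eqref{eq:index}, outside a single null set each person's choices on $D$ satisfy the hypothesis of Fact \ref{f:sy}. Extend her choices to $x\in C\setminus D$ by selecting a treatment that she takes at points of $D$ arbitrarily close to $x$. The weak inequalities pass to the limit, so Fact \ref{f:sy} gives constants $e_j$ for the treatments that she uses. If $C$ is bounded, give the unused treatments sufficiently negative constants. If $N=\cS$, then $\sup_{x\in D}\Pr[A(x)=j]=1$ for each $j$, so almost every person uses every treatment.

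The constants can be chosen measurably. Let $c_{jk}=\sup\{x_k-x_j:x\in D,\ A(x)=j\}$, with $\sup\emptyset=-\infty$. We have shown that the system $e_j-e_k\ge c_{jk}$ has a real solution. One solution is then obtained by taking $e_j$ to be the largest sum of $c$'s along a path that starts at $j$ and repeats no treatment, the empty path included. Set $\varepsilon_j=e_j-e_0$.

Now fix any $x\in C$. By Lemma \ref{lem:lip}, there are $x^n\in D$ converging to $x$ with $\sum_n\Pr[A(x^n)\neq A(x)]<\infty$. Almost surely $A(x^n)=A(x)$ for all large $n$, so $A(x)$ maximizes $x_j+\varepsilon_j$. Suppose that, with positive probability, a particular treatment $k\neq A(x)$ is also a maximizer. An arbitrarily small increase in the index of $k$ relative to the others would then move all of these people to $k$. This contradicts Lemma \ref{lem:lip}, so the maximizer is almost surely unique.
\end{proof}

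\begin{proof}[Proof of Theorem \ref{thm:main}]
For (a), take $O$ to be a ball around the point and apply Lemmas \ref{lem:local} and \ref{lem:taste}. For (b), necessity of Assumption \ref{a:mono} follows from \eqref{eq:onedir}, and sufficiency follows from Lemmas \ref{lem:local}, \ref{lem:global}, and \ref{lem:taste}. The statements about $\nu$ follow from Lemma \ref{lem:unique} and the connectedness of its domain.
\end{proof}

\subsection{Connection with Marginal Interventional Effects}

Let $Y(j)$ be the potential outcomes, and suppose that the instrument $Z$ is independent of the potential outcomes and potential treatments jointly. The vector $\varepsilon$ in Lemma \ref{lem:taste} is a function of countably many potential treatments. Hence $Z$ is independent of $(Y(0),\ldots,Y(d),\varepsilon)$, and we obtain the multinomial generalized Roy model with its usual independence assumption.

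Known calculations for that model now follow from monotonicity. Suppose that the model is smooth enough to differentiate under the integral. Let $\lambda_{jk}=\lambda_{kj}=-\partial\pi_j/\partial\nu_k$ be the density of people for whom $j$ and $k$ tie for first place, and let $\mathrm{MTE}_{jk}$ be their mean of $Y(k)-Y(j)$. An intervention that moves the index at rate $\dot\nu$ shifts people from $j$ to $k$ at rate $w_{jk}=\lambda_{jk}\max\{\dot\nu_k-\dot\nu_j,0\}$. Its effect per person shifted is
\[
\mathrm{MIE}=\frac{\mathbb{E}\big[\sum_{j\neq k}w_{jk}(Z)\,\mathrm{MTE}_{jk}(Z)\big]}{\mathbb{E}\big[\sum_{j\neq k}w_{jk}(Z)\big]}.
\]
For two treatments and an expansionary intervention, $w_{01}$ is the derivative of the propensity score, and this is the formula of Zhou and Opacic (2022). The formula is local, so part (a) of Theorem \ref{thm:main} justifies the weights at each interior propensity score without Assumption \ref{a:support}.

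The theorem also yields a test of monotonicity that needs no outcome data. Suppose that $z=(z_1,\ldots,z_d)$ ranges over a box on which the theorem applies, and that changing $z_k$ alone causes no switching among the treatments other than $k$. By \eqref{eq:index}, $\nu_k$ depends only on $z_k$. In the smooth case, $\lambda_{jk}=\lambda_{kj}$ then gives
\begin{equation}\label{eq:test}
\frac{\partial\pi_j/\partial z_k}{\partial\pi_k/\partial z_j}=\frac{\nu_k'(z_k)}{\nu_j'(z_j)}
\end{equation}
wherever the denominators are nonzero. With four or more treatments, and given Assumptions \ref{a:sub} and \ref{a:margin}, a failure of this factorization shows that some change in the instrument produces two-way flows.

\section{Three Treatments and Discrete Instruments}

Theorem \ref{thm:main} requires a fourth treatment and continuous variation. We now show that neither requirement can be removed. Table \ref{tab} summarizes the results.

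\begin{table}[ht]
\centering
\caption{Monotonicity and the ARUM under Assumptions \ref{a:sub} and \ref{a:margin}.}\label{tab}
\smallskip
\begin{tabular}{llll}
\hline
Treatments & Instrument & Condition equivalent to the ARUM & Source\\
\hline
$K=2$ & any & monotonicity & Vytlacil (2002)\\
$K=3$ & full support & monotonicity and closure & Theorem \ref{thm:three}\\
$K\ge4$ & full support & monotonicity & Theorem \ref{thm:main}\\
$K\ge3$ & discrete & none of bounded size & Theorem \ref{thm:discrete}\\
\hline
\end{tabular}
\end{table}

\subsection{Three Treatments}

\begin{theorem}\label{thm:three}
Let $K=3$, and let Assumptions \ref{a:mono}--\ref{a:support} hold. The ARUM holds on $\cZ$ if and only if $h_{12}(t_1,t_2)$ satisfies \eqref{eq:closure} on every open rectangle in $t(\cS)$. This condition does not follow from Assumptions \ref{a:mono}--\ref{a:support}, even if every person maximizes a transitive ranking.
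\end{theorem}

\begin{proof}
If \eqref{eq:closure} holds, Fact \ref{f:debreu} gives an additive index on each rectangle, and Lemmas \ref{lem:global} and \ref{lem:taste} give the ARUM. Conversely, if the ARUM holds, Lemma \ref{lem:unique}(b) shows that two steps offset each other exactly when they change $\nu_1$ and $\nu_2$ by equal amounts. This implies \eqref{eq:closure}.

For the last claim, let $\cZ=\R^2$. Take a smooth function $b$ that vanishes outside the disc of radius $1/2$ around $(3,3)$, with $b(3,3)>0$ and $|\nabla b|<1$. Put
\[
h_{01}(z)=z_1,\qquad h_{02}(z)=z_2,\qquad h_{12}(z)=H(z)=z_2-z_1+b(z),
\]
and $h_{kj}=-h_{jk}$. The function $H$ is strictly decreasing in $z_1$ and strictly increasing in $z_2$. Consequently, between any two points of the plane, the signs of the changes in the $h_{jk}$ define a strict weak order on the three treatments.

Let $V$ be standard bivariate normal. A person of type $V$ prefers $k$ to $j$ at $z$ if $h_{jk}(z)>h_{jk}(V)$. Her ranking is transitive and almost surely has no ties, and she takes her best treatment. A switch from $j$ to $k$ between $z$ and $z'$ requires
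\[
h_{jk}(z)<h_{jk}(V)<h_{jk}(z'),
\]
so Assumption \ref{a:mono} holds. Conversely, suppose that $h_{jk}(z)<h_{jk}(z')$. Among the types satisfying these inequalities, an open set never takes the third treatment at $z$, $z'$, or a given $z''$. For the pairs $\{0,1\}$, $\{0,2\}$, and $\{1,2\}$, respectively, take $V_2$ large, $V_1$ large, and both coordinates very negative. This proves Assumption \ref{a:margin}. It also shows that $F_{jk}>0$ exactly when $h_{jk}$ rises, which gives Assumption \ref{a:sub}.

The map $\pi:\R^2\to\cS$ is continuous. It is injective by Lemma \ref{lem:lip}, because any change in $z$ produces a flow. Its image is therefore open. Moreover, $\min_j\pi_j(z)\to0$ as $|z|\to\infty$, so the image is also closed in $\cS$. Assumption \ref{a:support} follows. Finally,
\[
H(0,0)=H(1,1),\qquad H(0,2)=H(1,3),\qquad H(2,0)=H(3,1),\qquad H(2,2)\neq H(3,3),
\]
which violates \eqref{eq:closure}.
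\end{proof}

In this example each instrument is specific to one treatment, and the failure is visible in the choice probabilities. Both $\partial\pi_1/\partial z_2$ and $\partial\pi_2/\partial z_1$ arise only from people on the margin between 1 and 2, so their ratio is $-(\partial H/\partial z_2)/(\partial H/\partial z_1)$. If this ratio factored as in \eqref{eq:test}, then $H$ would have the level curves of an additive function and would satisfy \eqref{eq:closure}.

\begin{rem}
The example also shows that Assumption \ref{a:sub} cannot be dropped from Theorem \ref{thm:main}. Add a treatment 3 that is taken whenever $z_3>V_3$, where $V_3$ is an independent standard normal variable, and let everyone else choose as before. Assumptions \ref{a:mono}, \ref{a:margin}, and \ref{a:support} continue to hold. An ARUM for this population would, after fixing $z_3$ and conditioning on $V_3>z_3$, give an ARUM for the original example.
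\end{rem}

\subsection{Discrete Instruments}

Monotonicity conditions in the literature can be checked by examining two instrument values at a time. The next result shows that, without continuous variation, no fixed number of values is enough.

\begin{theorem}\label{thm:discrete}
For every $K\ge3$ and every $n$, there are a finite set $\cZ$ and a population satisfying Assumptions \ref{a:mono}--\ref{a:margin} such that the ARUM holds on every subset of at most $n$ instrument values, but not on $\cZ$.
\end{theorem}

\begin{proof}
Consider a finite set of points in the plane, each with a sign. Call it \emph{balanced} if every line of the form $x_1=c$, $x_2=c$, or $x_2-x_1=c$ that meets it contains exactly two of its points, with opposite signs. Join each such pair by an edge, so that every point has three edges. An example is the hexagon with positive points $(1,0),(0,1),(-1,-1)$ and negative points $(1,1),(-1,0),(0,-1)$. Its graph is complete bipartite.

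Given a connected balanced set and one of its points $x$, place a small copy of the hexagon so that $x$ is a vertex of it with the opposite sign. Take the union and delete $x$. Each of the three lines through $x$ now contains one old point and one new point, with opposite signs. If the copy is small enough, its other lines miss the old points. The five new points are connected to each other and to all three former neighbors of $x$. The result is a connected balanced set with four more points. Repeating this step, we obtain a connected balanced set $\cZ$ with more than $n$ points.

Put $x_0=0$, and give the points further coordinates $x_3,\ldots,x_d$ so that $x_k-x_j$ has no ties on $\cZ$ when $j\ne k$ and $\max(j,k)\ge3$. For each pair $(j,k)$, order $\cZ$ by $x_k-x_j$. For the pairs $(0,1)$, $(1,2)$, and $(2,0)$, break ties by placing the positive point above the negative one, and use the reverse order for the reversed pair. For each pair and each gap between consecutive points, include a type of person who takes $j$ below the gap and $k$ above it. Give all types positive probability. Then $F_{jk}(z,z')>0$ exactly when $z'$ is above $z$ in the order for $(j,k)$. Assumptions \ref{a:mono} and \ref{a:margin} are immediate.

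Suppose that the ARUM held on $\cZ$. Each edge corresponds to one of the pairs $(0,1)$, $(1,2)$, $(2,0)$, and by \eqref{eq:onedir} the corresponding difference $\nu_k-\nu_j$ is larger at its positive end. Sum these strict inequalities over all edges. Each point contributes
\[
\pm\big[(\nu_1-\nu_0)+(\nu_2-\nu_1)+(\nu_0-\nu_2)\big]=0,
\]
so we obtain $0>0$.

Now let $\cZ'$ be a proper subset of $\cZ$. We seek numbers $u_{01}(z),u_{12}(z),u_{20}(z)$ that sum to zero at each $z\in\cZ'$, such that on every edge within $\cZ'$ the relevant number is larger at the positive end. If there were none, Gordan's theorem of the alternative would give nonnegative weights on the edges, not all zero and vanishing on edges not contained in $\cZ'$, with equal weights on the three edges at every point. By connectedness all weights would be equal. They would then all be zero, since $\cZ'$ is a proper subset. So the numbers exist.

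For small $s>0$, set $\nu_1=x_1+su_{01}$, $\nu_2=x_2-su_{20}$, and $\nu_l=x_l$ for $l\ge3$. The differences $\nu_k-\nu_j$ reproduce all the orders on $\cZ'$ without ties. A type that uses $j$ and $k$ is represented by placing $\varepsilon_j-\varepsilon_k$ in her gap and making her other tastes very low relative to these two. Thus the ARUM holds on $\cZ'$. Applying this construction to sets of two points shows that the flows between them are ordered by the changes in $\nu$, which gives Assumption \ref{a:sub}.
\end{proof}

\subsection{Connections to Existing Work}

The closest result is that of Vytlacil (2002), which covers $K=2$. For more treatments, Heckman and Pinto (2018) require that no treatment both gain and lose people under the same change in the instrument. They show that this is equivalent to a separate threshold equation for each treatment indicator. Their condition fails in the setting of Theorem \ref{thm:main}: by \eqref{eq:index}, whenever three indices change by different amounts, the middle treatment both gains and loses. Lee and Salani\'e (2018) take a threshold structure as given and study identification within it. Bai and Tabord-Meehan (2024) study designs in which each instrument value encourages a particular treatment. Theorem \ref{thm:main} does not require the analyst to know which treatments an instrument favors.

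Bhattacharya (2025) gives conditions on choice probabilities, with an observed price for each alternative, under which some additive model reproduces them. Our representation must reproduce every person's potential treatments, which is what allows it to be joined with potential outcomes. Mogstad et al.\ (2021) show that, with a binary treatment and several instruments, monotonicity forces people at the margin to trade off the instruments in the same way. Theorem \ref{thm:main} shows that with four treatments such agreement also ties all margins to one cardinal scale. Like their result, it can be read as a warning about the strength of monotonicity.

Several of our tools are classical. The use of a third coordinate to obtain the closure condition is familiar from web geometry (Blaschke and Bol 1938) and from Debreu's (1960) theorem on additive utility. Here the coordinates are not given, and Lemmas \ref{lem:lip} and \ref{lem:pair} construct them from the flows. The step from pairwise to cyclic consistency for an individual is due to Saks and Yu (2005). Theorem \ref{thm:discrete} follows the cancellation arguments of Scott and Suppes (1958) and Scott (1964), and our balanced sets are known in discrete tomography as switching components.

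\section{Concluding Remarks}

We have determined when the equivalence between monotonicity and the latent index model extends to unordered treatments. With continuous variation and populated margins, it holds for two treatments and for four or more, and it fails for three. The reason is that marginal interventions favoring two different treatments can be compared through a third one, and a fourth is needed to serve as the baseline. In applications with three treatments, the additive model therefore carries a restriction beyond monotonicity. In applications with more, an objection to additivity is also an objection to monotonicity or to one of the two auxiliary conditions.

Our positive results require $K-1$ continuous dimensions of variation in the propensity score, and the global statement requires full support. They establish a representation and do not by themselves identify the index from data. We also do not know whether Assumption \ref{a:margin} can be dispensed with when $K\ge4$. Future work could address that question, as well as models in which only some pairs of treatments share a margin.

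\section*{References}
\small
\begin{list}{}{\leftmargin=1.5em\itemindent=-1.5em\itemsep=0pt}
\item Bai, Y. and M. Tabord-Meehan (2024). Sharp testable implications of encouragement designs. Working paper.
\item Bhattacharya, D. (2025). Integrability and identification in multinomial choice models. \emph{Journal of Economic Theory}. arXiv:1902.11017.
\item Blaschke, W. and G. Bol (1938). \emph{Geometrie der Gewebe}. Springer.
\item Carneiro, P., J. J. Heckman, and E. Vytlacil (2010). Evaluating marginal policy changes and the average effect of treatment for individuals at the margin. \emph{Econometrica} 78.
\item Debreu, G. (1954). Representation of a preference ordering by a numerical function. In \emph{Decision Processes}. Wiley.
\item Debreu, G. (1960). Topological methods in cardinal utility theory. In \emph{Mathematical Methods in the Social Sciences, 1959}. Stanford University Press.
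\item Eilenberg, S. (1941). Ordered topological spaces. \emph{American Journal of Mathematics} 63.
\item Heckman, J. J. and R. Pinto (2018). Unordered monotonicity. \emph{Econometrica} 86.
\item Heckman, J. J., S. Urzua, and E. Vytlacil (2008). Instrumental variables in models with multiple outcomes: The general unordered case. \emph{Annales d'\'Economie et de Statistique} 91/92.
\item Heckman, J. J. and E. Vytlacil (2005). Structural equations, treatment effects, and econometric policy evaluation. \emph{Econometrica} 73.
\item Humphries, J. E., A. Ouss, K. Stavreva, M. T. Stevenson, and W. van Dijk (2025). Conviction, incarceration, and recidivism: Understanding the revolving door. \emph{Quarterly Journal of Economics} 140.
\item Imbens, G. W. and J. D. Angrist (1994). Identification and estimation of local average treatment effects. \emph{Econometrica} 62.
\item Kline, P. and C. R. Walters (2016). Evaluating public programs with close substitutes: The case of Head Start. \emph{Quarterly Journal of Economics} 131.
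\item Lee, S. and B. Salani\'e (2018). Identifying effects of multivalued treatments. \emph{Econometrica} 86.
\item Mogstad, M., A. Torgovitsky, and C. R. Walters (2021). The causal interpretation of two-stage least squares with multiple instrumental variables. \emph{American Economic Review} 111.
\item Navjeevan, M. and R. Pinto (2022). Ordered, unordered and minimal monotonicity criteria. Working paper.
\item Saks, M. and L. Yu (2005). Weak monotonicity suffices for truthfulness on convex domains. In \emph{Proceedings of the 6th ACM Conference on Electronic Commerce}.
\item Scott, D. (1964). Measurement structures and linear inequalities. \emph{Journal of Mathematical Psychology} 1.
\item Scott, D. and P. Suppes (1958). Foundational aspects of theories of measurement. \emph{Journal of Symbolic Logic} 23.
\item Vytlacil, E. (2002). Independence, monotonicity, and latent index models: An equivalence result. \emph{Econometrica} 70.
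\item Vytlacil, E. (2006). Ordered discrete-choice selection models and local average treatment effect assumptions: Equivalence, nonequivalence, and representation results. \emph{Review of Economics and Statistics} 88.
\item Wakker, P. P. (1989). \emph{Additive Representations of Preferences}. Kluwer.
\item Zhou, X. and A. Opacic (2022). Marginal interventional effects. arXiv preprint.
\end{list}
\end{document}
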